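# Closed Hamiltonian Stationary Lagrangian Surfaces in $\mathbb C^2$ of Negative Euler Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamiltonian stationary Lagrangian surfaces in $\mathbb C^2$ solve a Cauchy–Riemann system twisted by a harmonic $1$-form. By prescribing this form on surfaces with cylindrical necks, we show that a closed connected surface admits such an immersion if and only if its Euler characteristic is even and non-positive. We also show that any amount of Willmore energy can be lost in the necks of a sequence with fixed genus and area.

## 1 Introduction

Let $\Sigma$ be a closed connected surface and $f:\Sigma\to\mathbb C^2$ a Lagrangian immersion. After a local choice of orientation, the *Lagrangian angle* $\beta$ is defined by $f^*(dz_1\wedge dz_2)=e^{i\beta}dA$. Reversing the orientation adds $\pi$ to $\beta$, so $\gamma=d\beta$ is a globally defined closed $1$-form. The mean curvature vector, taken as the trace of the second fundamental form, is $H=J\nabla\beta$.

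The immersion is *Hamiltonian stationary* if it is critical for area under Hamiltonian deformations. By Oh [14], this holds exactly when $\gamma$ is harmonic. Writing $f=(z,\bar w)$ and using the induced conformal structure, the equations become

$$dw=e^{-i\beta}*dz,\qquad d\beta=\gamma,\qquad d\gamma=d*\gamma=0. \tag{1.1}$$

For $\gamma=0$ this is a Cauchy–Riemann system. The Willmore energy is

$$W(f)=\frac14\int_\Sigma|H|^2\,dA=\frac14\|\gamma\|_{L^2}^2. \tag{1.2}$$

On a cylinder in $\Sigma$ conformal to $[-R,R]\times\mathbb R/\mathbb Z$, let $S$ be the integral of $*\gamma$ over the central circle. Following Doicu and Fuchs [4], we call $S$ the *co-period* and $RS$ the *conformal co-period*.

We ask which closed surfaces carry a Hamiltonian stationary Lagrangian immersion. Two conditions are necessary.

**A1** The Euler characteristic $\chi(\Sigma)$ is even. Indeed, $T\Sigma\oplus T\Sigma$ is trivial for a Lagrangian immersion, so $w_2=w_1^2=0$.

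**A2** $\chi(\Sigma)\le0$. On the sphere $\gamma$ would vanish, and $\mathbb C^2$ contains no closed minimal surface.

The case $\chi=0$ is well understood. Oh [14] studied products of circles, and Castro and Urbano [2] found further tori. Hélein and Romon [8, 9] gave a linear Weierstrass representation and described all tori; see also Anciaux [1]. Klein bottles occur among the examples of Mironov [12].

Schoen and Wolfson [15] developed a variational theory whose solutions may have branch points and conical singularities. Gaia, Orriols and Rivière [5] used the linear system (1.1) to construct discs with such cones. In $\mathbb{CP}^2$, Haskins and Kapouleas [7] obtained minimal Lagrangian surfaces of higher genus. In $\mathbb C^2$, branched covers of tori give examples with branch points, but to our knowledge no closed immersed example with $\chi<0$ was known.

Our main result answers the question completely.

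**Theorem 1.** *A closed connected surface, orientable or not, admits a Hamiltonian stationary Lagrangian immersion into $\mathbb C^2$ if and only if it satisfies A1 and A2. If moreover $\chi<0$, it admits infinitely many such immersions, no two of which are similar, and none of which factors through a covering of degree greater than one.*

The construction also settles a compactness question. Chen and Ma [3] proved bubble tree convergence for closed Hamiltonian stationary Lagrangian surfaces of fixed genus with bounded area and Willmore energy. One may ask whether the limit and its bubbles account for all of $W$. In a free boundary setting, Gao, Wang and Zhu [6] recently gave a formula for the limiting energy that contains a collar term. They showed that this term vanishes when the cohomology class of the relevant $1$-forms is fixed. For closed surfaces in $\mathbb C^2$, the collars can carry any prescribed amount of energy.

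**Theorem 2.** *Let $\Sigma$ be orientable of genus $g\ge2$, and let $E>0$. There are Hamiltonian stationary Lagrangian immersions $f_k:\Sigma\to\mathbb C^2$ of equal area, a torus $T$ with $2g-2$ marked points, and a covering map $f_\infty$ from $T$ onto a Clifford torus, with the following properties.*

1. *After reparametrization, $f_k\to f_\infty$ smoothly away from the marked points.*
2. *The surface $\Sigma$ contains $g-1$ disjoint cylinders, conformal to $[-R_k,R_k]\times\mathbb R/\mathbb Z$, on which $\gamma_k=S_k\,ds$. Here $s$ is the axial coordinate, $S_k\to0$ and $R_kS_k\to\infty$.*
3. *The energy outside these cylinders tends to $W(f_\infty)$, while $W(f_k)\to W(f_\infty)+E$.*

A subcylinder of bounded length has energy $O(S_k^2)$. So no bubble captures any part of $E$.

**Remark 3.** The guiding idea comes from the analysis of $\mathcal H$-holomorphic curves in [4]. There a harmonic perturbation is absorbed by shifting the curve, in the $\mathbb R$-direction or along the Reeb flow, and its remaining effect on a long neck is measured by modulus times period. That paper also shows that an $L^2$ bound does not control this product, using forms whose periods or co-periods have size $R^{-1/2}$.

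We use these observations constructively. Multiplication by $e^{-i\beta/2}$, a shift along the Reeb flow of the round spheres in $\mathbb C^2$, turns (1.1) into a self-adjoint eigenvalue problem. We then prescribe the harmonic form on the necks. The rate $R^{-1/2}$ yields Theorem 2.

No theorem of [4] is used. Building surfaces by reflection goes back to Lawson [11], and closing a period by the intermediate value theorem is familiar from Karcher [10]. For minimal surfaces, flat polygons and eigenfunctions play related roles in Weber–Wolf [16] and Montiel–Ros [13].

### 1.1 Outline of the paper

In Section 2 we reduce (1.1) to $\Delta\psi+\frac14\psi=0$ on a flat polygon with two arms. A ground state on this polygon generates a closed surface by reflection, provided three period conditions hold. A positive ground state produces no branch points.

Section 3 proves Theorem 1. A quantity conserved along the arms reduces the period conditions to one real equation, which changes sign as the junction of the arms moves. This settles the orientable case. The non-orientable case needs a complex phase at the end of one arm, and we make that arm long to keep control of the solution.

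In Section 4 we make one arm both long and thin and prove Theorem 2. The facts about ground states are proved in Appendix A, and the analysis of long arms is in Appendix B.

## 2 Definitions and basic results

### 2.1 The linear system

We use conformal coordinates $(x,y)$ with $*dx=dy$. The following lemma is a form of the representation in [8, 9].

**Lemma 4.** *Let $\beta$ be harmonic and let $(z,w)$ be an $H^1$ solution of $dw=e^{-i\beta}*dz$. Then $z$ and $w$ are smooth. On $\{dz\ne0\}$, the map $f=(z,\bar w)$ is a conformal Hamiltonian stationary Lagrangian immersion with Lagrangian angle $\beta$ and area element $(|z_x|^2+|z_y|^2)\,dx\,dy$.*

*Proof.* The form $e^{-i\beta}*dz$ is closed, so $\Delta z=i\nabla\beta\cdot\nabla z$ weakly. This gives smoothness. The system says that

$$f_x=(z_x,\,-e^{i\beta}\bar z_y),\qquad f_y=(z_y,\,e^{i\beta}\bar z_x).$$

These vectors are orthogonal for the Hermitian product, and each has squared length $|z_x|^2+|z_y|^2$. Their determinant is $e^{i\beta}(|z_x|^2+|z_y|^2)$. Finally, harmonicity of $\beta$ is conformally invariant. ∎

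Put $z=e^{i\beta/2}\psi$. Since $\beta$ is harmonic, $e^{-i\beta}*dz$ is closed if and only if

$$\Delta\psi+\tfrac14|\nabla\beta|^2\psi=0. \tag{2.1}$$

We shall take $\beta=x$. Then the equations read

$$\Delta\psi+\tfrac14\psi=0,\qquad w_x=-e^{-ix/2}\psi_y,\qquad w_y=e^{-ix/2}\big(\psi_x+\tfrac i2\psi\big). \tag{2.2}$$

### 2.2 The polygon

Fix parameters

$$0<t<1,\qquad \pi\le a\le3\pi,\qquad \ell,L\ge4\pi,\qquad 0\le\alpha\le\pi/4,\qquad b>0,$$

and set $h=(1-t)b$ and $c=tb$. Consider the rectangles

$$Q_0=[0,a]\times[-c,h],\qquad Q_1=[a,\ell]\times[0,h],\qquad Q_2=[a,L]\times[-c,0].$$

Let $P$ be the disc obtained by attaching the *arms* $Q_1$ and $Q_2$ to $Q_0$ along $x=a$. The arms are not attached to each other. A slit separates them and ends at $p=(a,0)$.

The polygon $P$ has six right-angled corners and six edges. Three edges are horizontal, where the two sides of the slit count as one edge through $p$. The vertical edges $E_j\subset Q_j$ lie on the lines $x=x_j$ and carry phases $\alpha_j$, where

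$$(x_0,x_1,x_2)=(0,\ell,L),\qquad(\alpha_0,\alpha_1,\alpha_2)=(0,0,\alpha).$$

**Definition 5.** A function $\psi\in H^1(P;\mathbb C)$ is *admissible* if it vanishes on the horizontal edges and takes values in $e^{i\alpha_j}\mathbb R$ on $E_j$. A *ground state* is a nonzero admissible function minimizing $\int|\nabla\psi|^2/\int|\psi|^2$.

**Lemma 6.** *Fix all parameters except $b$.*

1. *There is exactly one $b$ for which the minimum equals $\frac14$. It depends continuously on $a$ and satisfies $2\pi\le b\le2\pi/(1-t)$.*
2. *If $\alpha=0$, every ground state is a real multiple of one function, which is positive off the horizontal edges.*
3. *Suppose that for every $a$ the ground state is unique up to a real factor and has $\operatorname{Re}\int_{Q_0}\psi\ne0$. Normalize it by $\|\psi\|_{L^2}=1$ and $\operatorname{Re}\int_{Q_0}\psi>0$. Then it depends continuously on $a$ in $H^1$.*

The proof is in Appendix A. From now on $b$ has this value and $\psi$ is a ground state.

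Continue $\psi$ oddly across the horizontal edges, and across $E_j$ by

$$\psi(2x_j-x,y)=e^{2i\alpha_j}\overline{\psi(x,y)}. \tag{2.3}$$

The continuation is a weak solution of (2.1), as one sees by symmetrizing test functions.

Near $p$ we use the coordinate $\xi=\sqrt{x-a+iy}$. It maps a neighbourhood of $p$ in $P$ to a half-disc, and $\beta=a+\operatorname{Re}\xi^2$. Equation (2.1) and the Dirichlet integral are conformally invariant. Hence the odd continuation across the diameter is again a weak solution.

We call these coordinate neighbourhoods *reflected charts*. In each of them $\psi$ is smooth. In particular, (2.3) gives

$$\psi_x\in ie^{i\alpha_j}\mathbb R\quad\text{on }E_j. \tag{2.4}$$

Set $z=e^{ix/2}\psi$. Since $P$ is simply connected, (2.2) defines $w$ up to a complex constant. Both functions are smooth in reflected charts, and hence continuous on $P$.

**Lemma 7.** *If $\psi$ is real and positive off the horizontal edges, then $dz\neq0$ at every point of $P$, in reflected charts.*

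*Proof.* We have $dz=e^{i\beta/2}(d\psi+\frac i2\psi\,d\beta)$. Off the horizontal edges, $\psi\,d\beta\ne0$, and so $dz\neq0$.

Now take a point of a horizontal edge. If it is a corner, first continue $\psi$ evenly across the vertical edge. If it is $p$, use the coordinate $\xi$. In all cases $\psi$ is positive and superharmonic in a half-disc centred at the point, and vanishes on the diameter. Hopf's lemma gives $d\psi\ne0$ at the centre. ∎

### 2.3 Reflection

To each edge we assign an involution of $\mathbb C^2$, its *mirror*. The horizontal edges get $\rho(z_1,z_2)=(-z_1,z_2)$, and $E_j$ gets

$$\sigma_j(z_1,z_2)=\big(e^{i(x_j+2\alpha_j)}\bar z_1,\;-e^{i(x_j-2\alpha_j)}\bar z_2\big).$$

Let $G$ be the group generated by the mirrors. The element $\rho$ is central, and

$$\sigma_j\sigma_0=\operatorname{diag}\big(e^{i(x_j+2\alpha_j)},\,e^{i(x_j-2\alpha_j)}\big). \tag{2.5}$$

The map $f=(z,\bar w)$ sends the horizontal edges into the fixed plane of $\rho$. It sends $E_j$ into the fixed plane of $\sigma_j$ exactly when the *period condition*

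$$\operatorname{Re}\big(e^{i(x_j/2-\alpha_j)}w\big)=0\quad\text{on }E_j \tag{2.6}$$

holds.

Define $\Sigma=(P\times G)/\!\sim$, where $(u,g)\sim(u,gs)$ whenever $u$ lies on an edge with mirror $s$.

**Proposition 8.** *Suppose that $G$ is finite and that (2.6) holds for $j=0,1,2$.*

1. *The space $\Sigma$ is a closed connected surface with $\chi(\Sigma)=-|G|/2$. It is orientable if and only if some homomorphism $G\to\{\pm1\}$ sends every mirror to $-1$.*
2. *The formula $f[u,g]=g\,f(u)$ defines a smooth map $\Sigma\to\mathbb C^2$.*
3. *If $dz\ne0$ on $P$, this map is a Hamiltonian stationary Lagrangian immersion. Its form $\gamma$ equals $\pm dx$ on each copy of $P$ and vanishes exactly at the copies of $p$. Its Willmore energy is $\frac14|G|\operatorname{Area}(P)$.*

*Proof.* Two copies of $P$ meet along each edge and four at each corner. So $\Sigma$ is a closed surface, with

$$\chi=|G|\big(1-\tfrac62+\tfrac64\big)=-\tfrac12|G|.$$

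It is connected because the mirrors generate $G$. An orientation amounts to a choice of signs on the copies that alternates across every edge. This gives the criterion in 1.

The reflected charts and their translates under $G$ form a conformal atlas. Across a horizontal edge, $z$ is continued oddly and $w$ evenly. Across $E_j$, the continuation is

$$z^*(x,y)=e^{i(x_j+2\alpha_j)}\,\overline{z(2x_j-x,y)},\qquad w^*(x,y)=-e^{-i(x_j-2\alpha_j)}\,\overline{w(2x_j-x,y)}.$$

Differentiation shows that both operations preserve the equations $w_x=-e^{-ix}z_y$ and $w_y=e^{-ix}z_x$.

The traces agree along the edges, because each edge is mapped into the fixed plane of its mirror. The continued pair is therefore an $H^1$ solution of $dw=e^{-i\beta}*dz$ in every reflected chart. This includes the chart $\xi$, where $\beta=a+\operatorname{Re}\xi^2$ is smooth and harmonic. Lemma 4 now applies.

The elements of $G$ are unitary or antiunitary, so they preserve the class of Hamiltonian stationary Lagrangian immersions. The formula for the energy follows from (1.2). ∎

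## 3 Proof of the existence theorem

### 3.1 Periods along the necks

After reflection, each rectangle $Q_j$ becomes part of a cylinder on which $\gamma=\pm dx$. Let $m_j$ be the mean value of $w$ over $Q_j$, and put

$$\delta=m_1-m_2.$$

The number $\delta$ does not depend on the additive constant in $w$.

**Lemma 9.**

1. *The mean of $w$ over every vertical cross-section of $Q_j$ equals $m_j$. In particular, $m_0=(1-t)m_1+tm_2$.*
2. *Condition (2.6) holds on $E_j$ if and only if $\operatorname{Re}(e^{i(x_j/2-\alpha_j)}m_j)=0$.*
3. *Suppose that $\psi$ is real and positive off the horizontal edges. Then $y\mapsto\operatorname{Im}(e^{ia/2}w(a,y))$ is strictly increasing on $[-c,h]$, and*

$$\operatorname{Im}(e^{ia/2}\delta)>0. \tag{3.1}$$

*Proof.* By (2.2), the $x$-derivative of $\int w\,dy$ over a cross-section of $Q_j$ is $-e^{-ix/2}\int\psi_y\,dy$. This vanishes, since $\psi$ is zero at both ends of the cross-section. Comparing the three cross-sections at $x=a$ gives the relation in 1.

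By (2.2), (2.4) and admissibility, $e^{i(x_j/2-\alpha_j)}w_y$ is purely imaginary on $E_j$. The left side of (2.6) is therefore constant along $E_j$ and equals its mean. This proves 2.

If $\psi$ is real, then $\partial_y\operatorname{Im}(e^{ia/2}w)=\psi/2$ on $x=a$. Moreover, $w$ is continuous at $p$. Since $m_1$ and $m_2$ are the means of $w(a,\cdot)$ over $[0,h]$ and $[-c,0]$, assertion 3 follows. ∎

**Corollary 10.** *Suppose that $L-2\alpha\in2\pi\mathbb Z$ and $\operatorname{Re}\delta=0$. Choose the additive constant in $w$ so that $m_1=0$. Then all three period conditions hold.*

*Proof.* The numbers $m_2=-\delta$ and $m_0=-t\delta$ are purely imaginary, and $e^{i(L/2-\alpha)}=\pm1$. Apply Lemma 9(2). ∎

For a positive ground state, (3.1) gives

$$\operatorname{Re}\delta>0\ \text{ if }a=\pi,\qquad \operatorname{Re}\delta<0\ \text{ if }a=3\pi. \tag{3.2}$$

### 3.2 Orientable surfaces

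Let $q\ge1$ and $N\ge2$ be integers, and let $t\in(0,1)$ be arbitrary. Choose

$$\alpha=0,\qquad \ell=4\pi+\frac{2\pi}q,\qquad L=2\pi N. \tag{3.3}$$

By Lemma 6, the normalized positive ground state depends continuously on $a$, and hence so does $\delta$. By (3.2), there is $a\in(\pi,3\pi)$ with $\operatorname{Re}\delta=0$. Corollary 10 gives the period conditions, and Lemma 7 gives $dz\neq0$.

Here $\sigma_2=\sigma_0$, and $\sigma_1\sigma_0$ is the scalar $e^{2\pi i/q}$. Thus $\langle\sigma_0,\sigma_1\rangle$ is dihedral of order $2q$. Its unitary elements are scalars, so it does not contain $\rho$. It follows that

$$G=\langle\rho\rangle\times\langle\sigma_0,\sigma_1\rangle$$

has order $4q$ and admits a homomorphism sending every mirror to $-1$. Proposition 8 yields a Hamiltonian stationary Lagrangian immersion of the orientable surface of genus $q+1$.

### 3.3 Non-orientable surfaces

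Let $q\ge1$, and choose

$$t=\frac14,\qquad \alpha=\frac{\pi}{4q},\qquad \ell=4\pi,\qquad L=2\pi N+2\alpha. \tag{3.4}$$

The ground state is no longer real. The properties we need are restored when the second arm is long.

**Proposition 11.** *Fix $t=\frac14$, $\ell=4\pi$ and $\alpha\in(0,\pi/4]$. For all sufficiently large $L$ and all $a\in[\pi,3\pi]$, the following hold.*

1. *The ground state is unique up to a real factor, and $\operatorname{Re}\int_{Q_0}\psi\ne0$.*
2. *With the normalization of Lemma 6(3), the inequalities (3.2) hold.*
3. *We have $dz\ne0$ at every point of $P$, in reflected charts.*

This is proved in Appendix B. For large $N$, Lemma 6(3) and the intermediate value theorem again give $a$ with $\operatorname{Re}\delta=0$. Corollary 10 and Proposition 8 then produce a Hamiltonian stationary Lagrangian immersion, once we know that $G$ is finite.

In this case $\sigma_1=\sigma_0$, and (2.5) gives

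$$\sigma_2\sigma_0=\operatorname{diag}(e^{i\pi/q},1),\qquad(\sigma_2\sigma_0)^q=\rho.$$

So $G$ is dihedral of order $4q$, and $\chi(\Sigma)=-2q$. The mirror $\rho$ is a product of an even number of mirrors. Hence $\Sigma$ is non-orientable.

### 3.4 End of the proof

*Proof of Theorem 1.* The necessity of A1 and A2 was shown in the introduction.

For $\chi=0$ we use known examples. A product of circles gives the torus. The map

$$(x,y)\mapsto\big(e^{ix}\cos y,\;2^{-1/2}e^{2ix}\sin y\big)$$

is a Lagrangian immersion, conformal to $2dx^2+dy^2$, with angle $3x+\pi/2$. It is invariant under $(x,y)\mapsto(x+\pi,\pi-y)$ and $(x,y)\mapsto(x,y+2\pi)$, and so gives the Klein bottle.

Sections 3.2 and 3.3 cover all surfaces with $\chi=-2q<0$. For fixed $t$, Proposition 8 gives

$$W\ge q\,c\,(L-a)\ge2\pi t\,q\,(L-3\pi),$$

which tends to infinity with $N$. Since $W$ is invariant under similarities, we obtain infinitely many non-similar immersions.

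It remains to exclude multiple covers. Identify $p$ with $[p,1]$. If $f$ factored through a covering of degree greater than one, a second point of $\Sigma$ would have the same image germ as $p$. The form $\gamma$ would vanish at this point, so the point would be $[p,g]$ with $g\notin\{1,\rho\}$. Then $g$ would map the image germ at $p$ to itself.

In the chart $\xi$, the function $z$ is odd across the real axis and $dz(0)\ne0$. So the germ meets $\{z_1=0\}$ exactly in the image of the real axis. Along this curve, $\beta=a+\xi^2$ has a strict minimum at $p$. Every element of $G$ preserves $\{z_1=0\}$, and an antiunitary element replaces $\beta$ by a constant minus $\beta$. Therefore $g$ is unitary, say $g=\operatorname{diag}(u,v)$.

Since $z$ is odd and $w$ is even, the tangent plane at $p$ is the product of a real line in each coordinate axis. Thus $u,v\in\{\pm1\}$. In the non-orientable case, every unitary element of $G$ has $v=1$. In the orientable case, $m_1=0$ and Lemma 9(3) give $\operatorname{Im}(e^{ia/2}w(p))<0$. As $g$ fixes $f(p)=(0,\overline{w(p)})\neq 0$, we again have $v=1$. Hence $g\in\{1,\rho\}$, a contradiction. ∎

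## 4 Discussion on the conformal co-period

In Section 3.2 the relative width $t$ of the second arm and its length $L$ were independent parameters. We now let $t\to0$ and $L\to\infty$ together.

*Proof of Theorem 2.* Put $q=g-1$. For large $k$, let $f_k$ be an immersion from Section 3.2 with

$$N=k,\qquad t=\frac{E}{4\pi^2qk}.$$

Pass to a subsequence along which $a$ converges. Lemma 6 gives $b\to2\pi$ and $h\to2\pi$. Consequently $c\to0$ and $cL\to E/q$.

Normalize the positive ground state by $\int_P\psi^2=\pi\ell$, so that $\int_P|\nabla\psi|^2=\pi\ell/4$. By Lemma 4, the area of $f_k$ is

$$4q\int_P\big(|\nabla\psi|^2+\tfrac14\psi^2\big)=2\pi q\ell,$$

which is independent of $k$.

*The thick part.* Since $\psi$ vanishes on $y=-c$, we have

$$\int_{P\cap\{y<0\}}\psi^2\le c^2\int_P|\nabla\psi|^2\to0,\qquad \int_0^a\psi(x,0)^2\,dx\le c\int_P|\nabla\psi|^2\to0.$$

Consider a weak $H^1$ limit of $\psi$ on $[0,\ell]\times[0,2\pi]$. It is non-negative and vanishes on both horizontal sides. Its squared $L^2$ norm is $\pi\ell$, and its Dirichlet integral is at most $\pi\ell/4$. Equality therefore holds in the Poincaré inequality in the variable $y$, and the limit is $\sin(y/2)$.

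By (2.2) and $m_1=0$, the functions $w$ converge to $-ie^{-ix/2}\cos(y/2)$. So the limit of $f_k$ on this rectangle is

$$f_\infty(x,y)=e^{ix/2}\big(\sin(y/2),\;i\cos(y/2)\big).$$

Reflecting the rectangle under $G$ gives the torus

$$T=\mathbb R^2/(2q\ell\,\mathbb Z\times4\pi\mathbb Z).$$

The map $f_\infty$ is a covering from $T$ onto the Clifford torus $\{|z_1+z_2|=|z_1-z_2|=1\}$. We mark the $2q$ copies of the limit of $p$. Away from these points the flat reflected charts converge, and elliptic estimates for (2.2) give smooth convergence. This proves assertion 1.

*The thin part.* The $4q$ copies of $Q_2$ form $q$ flat cylinders, each of circumference $2c$ and length $2(L-a)$. Rescale the circumference to $1$, and orient the axial coordinate $s$ suitably. Then $\gamma_k=S_k\,ds$, with

$$S_k=2c\to0,\qquad R_k=\frac{L-a}{2c},\qquad R_kS_k=L-a\to\infty.$$

This proves assertion 2. The total Willmore energy of the cylinders is

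$$\tfrac12\,qR_kS_k^2=q\,c\,(L-a)\longrightarrow E.$$

The energy of their complement is

$$q\big(ab+(\ell-a)h\big)\longrightarrow2\pi q\ell=W(f_\infty).$$

This proves assertion 3. ∎

**Remark 12.** The co-periods satisfy $S_k\sim(2E/q)^{1/2}R_k^{-1/2}$, which is the rate found for abstract harmonic forms in [4, Section 4]. The Lagrangian angle changes by $2(L-a)\to\infty$ across each neck. In particular, the cohomology classes of the $\gamma_k$ are unbounded, and the fixed-class hypothesis of [6] has no counterpart here.

## Appendix A. Ground states

*Proof of Lemma 6.* The minimum $\lambda(a,b)$ is attained, by Rellich's theorem on each of the three rectangles.

Every vertical cross-section has length at most $b$, and admissible functions vanish at both of its ends. Hence $\lambda\ge(\pi/b)^2$. The function equal to $\sin(\pi y/h)$ on $(Q_0\cup Q_1)\cap\{y\ge0\}$, and to zero elsewhere, is admissible. Thus

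$$\Big(\frac\pi b\Big)^2\le\lambda(a,b)\le\Big(\frac\pi{(1-t)b}\Big)^2. \tag{A.1}$$

Substituting $y=by'$ turns the quotient into

$$\frac{\|\psi_x\|^2+b^{-2}\|\psi_{y'}\|^2}{\|\psi\|^2}$$

on a domain independent of $b$. Since $\psi_{y'}\not\equiv0$ for nonzero admissible $\psi$, the minimum is strictly decreasing in $b$.

The dependence on $a$ can be removed by a piecewise linear substitution in $x\in[0,4\pi]$ that fixes the endpoints. All the problems are then posed on one space of functions, with coefficients that depend continuously on $(a,b)$ in the uniform norm. Continuity in $H^1$ is understood through this identification. It follows that $\lambda$ is continuous. Together with (A.1), this proves 1.

Let $\alpha=0$ and let $\psi$ be a ground state. Both $\operatorname{Re}\psi$ and $\operatorname{Im}\psi$ are admissible, so each is either zero or a ground state. If $u$ is a real ground state, then so is $|u|$. Apply the strong maximum principle to $|u|$, continued evenly across the vertical edges. It shows that $u$ has a strict sign off the horizontal edges. Since $\operatorname{Im}\psi$ vanishes on $E_0$, it is zero. Two functions of one sign cannot be orthogonal, so the real ground state is unique up to a factor. This proves 2.

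For 3, let $a_n\to a$. A subsequence of the normalized ground states converges, weakly in $H^1$ and strongly in $L^2$, to a ground state of norm one. The Dirichlet integrals also converge, so the convergence is strong in $H^1$. Uniqueness and the sign condition determine the limit. ∎

## Appendix B. Long arms

*Proof of Proposition 11.* By Lemma 6, $c=b/4$ lies in $[\pi/2,2\pi/3]$. Put

$$\mu=\pi/c,\qquad \kappa_j=\sqrt{j^2\mu^2-\tfrac14}\quad(j\ge1).$$

Then $\kappa_1>1$ and $\kappa_j\ge j\kappa_1$.

On $Q_2$, write $\eta=y+c$ and expand a ground state of $L^2$ norm one as $\psi=\sum_j\psi_j(x)\sin(j\mu\eta)$. We have $\psi_j''=\kappa_j^2\psi_j$. At $x=L$, the number $e^{-i\alpha}\psi_j$ is real and $e^{-i\alpha}\psi_j'$ is purely imaginary. Hence

$$\psi_j(x)=A_je^{-\kappa_j(x-a)}+e^{2i\alpha}\bar A_j\,e^{-\kappa_j(2L-a-x)}. \tag{B.1}$$

Since $L-a\ge\pi$, we have $|A_j|\le2|\psi_j(a)|$. The trace theorem bounds $\sum|A_j|^2$ uniformly, and so

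$$\|\psi(x,\cdot)\|_{L^2}\le Ce^{-(x-a)}\qquad\text{on }Q_2, \tag{B.2}$$

with $C$ independent of $a$ and $L$.

*The limit.* Take any sequence $L_n\to\infty$, any $a_n\in[\pi,3\pi]$, and ground states $\psi^{(n)}$ of norm one. After passing to a subsequence, $a_n\to a$ and $b_n\to b$. Let $P_\infty$ be the limiting polygon, whose second arm is a half-strip. We may assume that $\psi^{(n)}$ converges weakly in $H^1$ on bounded sets to a function $\psi^\infty$ on $P_\infty$.

By (B.2), no $L^2$ mass escapes. So $\psi^\infty$ has norm one and Dirichlet integral at most $\frac14$. It vanishes on the horizontal edges and is real on $E_0$ and $E_1$.

Any function on $P_\infty$ with these boundary conditions and bounded support is admissible for large $n$, after the substitutions of Appendix A. Its quotient is therefore at least $\frac14$. By density, $\psi^\infty$ is a ground state on $P_\infty$. The proof of Lemma 6(2) shows that it is real and has a strict sign off the horizontal edges. By elliptic estimates, the convergence is smooth in reflected charts over bounded sets.

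*Assertion 1.* Suppose uniqueness fails along a sequence $L_n\to\infty$. Choose two normalized ground states for each $n$, orthogonal for the real inner product. By (B.2), their limits are orthogonal. This is impossible for two functions that each have one sign. Similarly, $\operatorname{Re}\int_{Q_0}\psi^{(n)}$ cannot vanish along such a sequence. With the normalization of Lemma 6(3), every limit $\psi^\infty$ is positive.

*Assertion 2.* By Lemma 9(1), $\delta$ can be computed on the bounded part $x\le4\pi$ of the polygon. It therefore converges to the corresponding number for $\psi^\infty$. The proof of Lemma 9(3) applies to $\psi^\infty$, so the limit satisfies (3.1). Taking $a_n=\pi$ and $a_n=3\pi$ gives (3.2) for all large $L$.

*Assertion 3.* Suppose that $dz^{(n)}$ vanishes at points $(x_n,y_n)$, along a sequence $L_n\to\infty$. If $x_n$ is bounded along a subsequence, smooth convergence produces a zero of $dz^\infty$. This contradicts Lemma 7, whose proof is local and applies on $P_\infty$.

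We may thus assume that $x_n\to\infty$. Pass to a subsequence along which

$$y_n+c_n\to\eta\in[0,c],\qquad e^{-2\kappa_1(L_n-x_n)}\to r\in[0,1].$$

The coefficient $A_1$ converges to

$$A=\frac2c\int_0^c\psi^\infty(a,\eta'-c)\sin(\mu\eta')\,d\eta'>0.$$

Multiply $\psi^{(n)}$ and its first derivatives at $(x_n,y_n)$ by $e^{\kappa_1(x_n-a_n)}$. By (B.1) and $\kappa_j\ge j\kappa_1$, the terms with $j\ge2$ tend to zero in sum. The rescaled values have the following limits:

$$\begin{aligned}
\psi&\to A\,(1+re^{2i\alpha})\sin\mu\eta,\\
\psi_x&\to A\kappa_1(-1+re^{2i\alpha})\sin\mu\eta,\\
\psi_y&\to A\mu\,(1+re^{2i\alpha})\cos\mu\eta.
\end{aligned}$$

The condition $dz=0$ means that $\psi_y=0$ and $\psi_x+\frac i2\psi=0$. Since $0<2\alpha\le\pi/2$, we have $1+re^{2i\alpha}\neq0$. The first equation therefore forces $\cos\mu\eta=0$, so $\sin\mu\eta=1$. The imaginary part of the second equation then reads

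$$\kappa_1r\sin2\alpha+\tfrac12(1+r\cos2\alpha)=0.$$

The left side is at least $\frac12$. This contradiction completes the proof. ∎
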